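\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\cf}{\mathrm{cf}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\BE}{\mathrm{BE}}
\newcommand{\Fn}{\mathrm{Fn}}
\newcommand{\code}{\mathrm{code}}
\newcommand{\size}[1]{\left\vert #1 \right\vert}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\title[Chromatic numbers and $\om_1$-strongly compact cardinals]
{Countably chromatic graphs and $\om_1$-strongly compact cardinals}
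\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{chromatic number, de Bruijn--Erd\H os theorem, incompactness,
$\om_1$-strongly compact cardinal, uniform ultrafilter}
\subjclass[2020]{Primary 03E55, 05C63; Secondary 03E05, 05C15}

\begin{document}

\begin{abstract}
We prove in ZFC that there is a graph of size $\aleph_{\om+1}$ and chromatic number
$\aleph_1$ all of whose smaller subgraphs are countably chromatic. This answers a question
of Erd\H os and Hajnal. We then show that, if there is no weakly Mahlo cardinal
$\le 2^\om$, the following are equivalent for an uncountable cardinal $\ka$:
(1) $\ka$ is $\om_1$-strongly compact, and
(2) a graph is countably chromatic whenever all its subgraphs of size $<\ka$ are.
The equivalence can fail if no assumption is made on the continuum.
\end{abstract}
\maketitle

\section{Introduction}

The following weakening of strong compactness is due to Bagaria and Magidor.

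\begin{define}[\cite{BM1,BM2}]
For uncountable cardinals $\delta\le\ka$, we call $\ka$ \emph{$\delta$-strongly compact} if
each $\ka$-complete filter, over any set, is contained in a $\delta$-complete ultrafilter.
\end{define}

These cardinals have been characterized by products of Lindel\"of spaces and by uniform
ultrafilters, see Bagaria--Magidor \cite{BM2} and Usuba \cite{U}. Our subject is their
connection with a much older compactness problem, the one for chromatic numbers.

By the theorem of de Bruijn and Erd\H os \cite{BE}, for finite $n$ a graph is $n$-colorable
as soon as its finite subgraphs are. Call a graph \emph{countably chromatic} if its
chromatic number is at most $\aleph_0$. For an uncountable cardinal $\ka$, consider the
following analogue.
\begin{quote}
$\BE(\ka)$: If all subgraphs of a graph $\Gamma$ of size $<\ka$ are countably chromatic,
then so is $\Gamma$.
\end{quote}
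It is well known that $\BE(\ka)$ holds if $\ka$ is $\om_1$-strongly compact.
In the other direction, Erd\H os and Hajnal \cite{EH} found, for each $n<\om$, an
uncountably chromatic graph of size $\beth_n^+$ whose smaller subgraphs are countably
chromatic. Thus $\BE(\ka)$ implies $\ka\ge\beth_\om$. They asked whether, at least under
GCH, there is such a graph of size $\aleph_{\om+1}$.

Examples have been obtained from non-reflecting stationary sets, almost free families, and
square principles (Todor\v cevi\'c \cite{T}, Shelah \cite{Sh90,Sh13},
Lambie-Hanson--Rinot \cite{LR}). On the other hand, Shelah \cite{Sh90} used large cardinals
to build a model of GCH in which, for $1\le n<\om$, a graph of size $\aleph_{\om+1}$ has
chromatic number $\le\aleph_n$ whenever its smaller subgraphs do. To our knowledge the case
$n=0$ has remained open (see \cite{LR}), and it was not known whether GCH refutes
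$\BE(\aleph_\om)$.

We answer the question of Erd\H os and Hajnal in ZFC. Greatly Mahlo cardinals, which appear
in the statements, are defined below. They are weakly Mahlo, and we do not require them to
be strong limits.

\begin{thm}\label{thmA}
\begin{enumerate}
\item Let $\la=\aleph_{\om+1}$, or $\la=\aleph_n$ with $1\le n<\om$. There is a graph of
size $\la$ and chromatic number $\aleph_1$ whose subgraphs of size $<\la$ are all countably
chromatic.
\item Let $\la$ be a regular uncountable cardinal, and suppose no cardinal $\le\la$ is
greatly Mahlo. There is a graph of size $\cf([\la]^\om,\subseteq)$ and chromatic number
$\aleph_1$ whose subgraphs of size $<\la$ are all countably chromatic.
\end{enumerate}
\end{thm}

Under GCH the graph in (2) has size exactly $\la$. Shelah's model shows that for
$\la=\aleph_{\om+1}$ the chromatic number $\aleph_1$ cannot be increased in ZFC.

By (2), $\BE(\ka)$ implies that there is a weakly Mahlo cardinal $\le\ka$. Unless the
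continuum is very large, we can say exactly when $\BE(\ka)$ holds.

\begin{thm}\label{thmB}
Suppose no cardinal $\le 2^\om$ is greatly Mahlo. Then for every uncountable cardinal
$\ka$ the following are equivalent:
\begin{enumerate}
\item $\ka$ is $\om_1$-strongly compact.
\item $\BE(\ka)$ holds.
\end{enumerate}
\end{thm}

This is deduced from a statement about a single filter, Theorem \ref{filter}.
We also show that some assumption on the continuum is needed.

\begin{thm}\label{thmC}
Suppose GCH holds and the least $\om_1$-strongly compact cardinal $\ka$ is singular. Then
there is an extension by Cohen reals in which $\BE(\ka)$ holds and $\ka$ is not
$\om_1$-strongly compact.
\end{thm}

Bagaria and Magidor \cite{BM1} made the least $\om_1$-strongly compact cardinal singular by
Radin forcing at a supercompact cardinal. This forcing preserves GCH, so the hypothesis of
Theorem \ref{thmC} is consistent relative to a supercompact cardinal.

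We close the introduction with notation and the results that we quote. Filters are proper,
and $\cont=2^\om$. For a regular uncountable $\mu$ and $T\subseteq\mu$, let
\[
\Tr(T)=\{\gamma<\mu\mid \cf(\gamma)>\om\text{ and $T\cap\gamma$ is stationary in $\gamma$}\}.
\]
In particular $\Tr(\mu)$ is the set of ordinals below $\mu$ of uncountable cofinality.
Normal filters over $\mu$ are required to contain all clubs.

\begin{define}[cf.\ \cite{BTW}]
A regular uncountable cardinal $\mu$ is \emph{greatly Mahlo} if some normal filter over
$\mu$ is closed under the operation $\Tr$.
\end{define}

\begin{fact}[\cite{BM1,BM2}, {\cite[Theorem 1.2]{U}}]\label{sc}
For an uncountable cardinal $\ka$, each of the following is equivalent to $\ka$ being
$\om_1$-strongly compact:
\begin{enumerate}
\item $\p_\ka\la$ carries a $\sigma$-complete fine ultrafilter for every $\la\ge\ka$.
\item Every regular $\la\ge\ka$ carries a $\sigma$-complete uniform ultrafilter.
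\end{enumerate}
Moreover, the cofinality of the least $\om_1$-strongly compact cardinal is at least the
first measurable cardinal.
\end{fact}

\begin{fact}[Shelah]\label{pcf}
\begin{enumerate}
\item \textup{(\cite{Sh93})} For every uncountable cardinal $\la$, there is a stationary
subset of $[\la]^\om$ of size $\cf([\la]^\om,\subseteq)$.
\item \textup{(\cite{Sh94}, see also \cite{E})} Suppose
$\cf([\aleph_\om]^\om,\subseteq)$, which equals $\mathrm{pp}(\aleph_\om)$, is greater than
$\aleph_{\om+1}$. Then there are $a_\alpha\in[\aleph_\om]^\om$ $(\alpha<\aleph_{\om+1})$
such that for every $\gamma<\aleph_{\om+1}$, the sets $a_\alpha$ $(\alpha<\gamma)$ can be
made pairwise disjoint by removing a finite set from each.
\end{enumerate}
\end{fact}

Fact \ref{pcf} is used only to control the size of the graphs in Theorem \ref{thmA}.

\section{On graphs of functions}

We use the following form of a graph of Erd\H os and Hajnal \cite{EH}.

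\begin{define}
For a filter $F$ over a set $S$, let $\Gamma(F)$ be the graph on ${}^S\om$ in which $f$ and
$g$ are adjacent if $\{s\in S\mid f(s)\neq g(s)\}\in F$.
\end{define}

\begin{lemma}\label{easy}
Let $F$ be a filter over $S$, and $\ka$ an uncountable cardinal.
\begin{enumerate}
\item If $F$ is $\ka$-complete, then all subgraphs of $\Gamma(F)$ of size $<\ka$ are
countably chromatic. The same holds for any graph with a homomorphism into $\Gamma(F)$.
\item If $F$ extends to a $\sigma$-complete ultrafilter, then $\Gamma(F)$ is countably
chromatic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given fewer than $\ka$ edges, there is $s\in S$ with $f(s)\neq g(s)$ for each of these
edges $\{f,g\}$. Color $f$ by $f(s)$. Colorings pull back along homomorphisms.

(2) Color $f$ by the value that it takes on a set in the ultrafilter.
\end{proof}

Given a countable coloring of $\Gamma(F)$, we want two functions of the same color which
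differ almost everywhere. The next lemma lets us ignore all agreements at values above a
bound depending on the color.

\begin{lemma}\label{tag}
Let $F$ be a filter over $S$, and let $h_v:S\to\om$ for $v\in\Lambda$. Suppose:
\begin{itemize}
\item[$(*)$] For every $\ell:\Lambda\to\om$ there are $v,v'\in\Lambda$, $n<\om$, and
$A\in F$ such that $\ell(v)=\ell(v')=n$, and no $s\in A$ satisfies
$h_v(s)=h_{v'}(s)\le n$.
\end{itemize}
Then there is a graph of size $\size{\Lambda}\cdot\aleph_1$ and chromatic number $\aleph_1$
which has a homomorphism into $\Gamma(F)$.
\end{lemma}
\begin{proof}
Fix $R\subseteq{}^\om2$ of size $\aleph_1$. For $\seq{v,x}\in\Lambda\times R$, let
\[
f_{v,x}(s)=x\rest h_v(s)\qquad(s\in S).
\]
Identifying ${}^{<\om}2$ with $\om$, we regard $f_{v,x}$ as a vertex of $\Gamma(F)$. Join
$\seq{v,x}$ and $\seq{v',y}$ if $x\neq y$ and $f_{v,x}$ is adjacent to $f_{v',y}$. This
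graph on $\Lambda\times R$ has a homomorphism into $\Gamma(F)$, and the projection to $R$
is a proper coloring with $\aleph_1$ colors.

Suppose it has a proper coloring with values in $\om$. For each $v$, choose distinct
$x_v,y_v\in R$ such that $\seq{v,x_v}$ and $\seq{v,y_v}$ have the same color $k_v$. Let
$\tau_v$ be the longest common initial segment of $x_v$ and $y_v$. We may assume that $x_v$
extends $\tau_v{}^\frown0$ and $y_v$ extends $\tau_v{}^\frown1$. Fix an injection
$\pi:\om\times{}^{<\om}2\to\om$ with $\pi(k,\tau)\ge\size{\tau}$, and apply $(*)$ to
$\ell(v)=\pi(k_v,\tau_v)$.

We obtain $v,v',n,A$ with $k_v=k_{v'}$ and $\tau_v=\tau_{v'}$. In particular
$x_v\neq y_{v'}$. If $f_{v,x_v}(s)=f_{v',y_{v'}}(s)$, then
$h_v(s)=h_{v'}(s)\le\size{\tau_v}\le n$, so $s\notin A$. Hence $\seq{v,x_v}$ and
$\seq{v',y_{v'}}$ are adjacent vertices of the same color, a contradiction.
\end{proof}

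\section{On pairs of countable models}\label{models}

Our functions $h_v$ will come from countable models. To a model $M$ and a point
$s\notin M$ we attach an element $w(M,s)$ of $M$, and the function records the position of
$w(M,s)$ in an enumeration of $M$. By Lemma \ref{tag} and Fodor's lemma, only finitely many
fixed values of $w(M,s)$ will matter. In this section we find two models which never share
any of these values.

\begin{lemma}\label{traces}
Let $\mu>\om_1$ be regular and not greatly Mahlo. Then there are sets
$T_\xi\subseteq\Tr(\mu)$ $(\xi<\mu)$ such that the intersection of any finitely many
$T_\xi$'s is stationary, and the diagonal intersection
$\bigtriangleup_{\xi<\mu}\Tr(T_\xi)$ is non-stationary.
\end{lemma}
\begin{proof}
For a non-empty $\mathcal A\subseteq\p(\mu)$, let $N(\mathcal A)$ consist of the subsets of
$\mu$ which include $C\cap\bigtriangleup_{\xi<\mu}A_\xi$ for some club $C$ and some
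$A_\xi\in\mathcal A$. It includes $\mathcal A$, and it is either a normal filter or
$\p(\mu)$. Define an increasing sequence by
\[
D_\eta=N\Bigl(\Bigl\{\Tr(T)\Bigm| T\in\{\mu\}\cup\bigcup_{\zeta<\eta}D_\zeta\Bigr\}\Bigr).
\]
Its eventual value is closed under $\Tr$, hence is $\p(\mu)$. Let $\eta$ be least with
$D_\eta=\p(\mu)$. Since $\Tr(\mu)$ is stationary, $\eta>0$. So
$D=\bigcup_{\zeta<\eta}D_\zeta$ is a filter of stationary sets, and $\Tr(\mu)\in D$. As
$\emptyset\in D_\eta$, there are $T_\xi\in D$ with $\bigtriangleup_{\xi<\mu}\Tr(T_\xi)$
non-stationary. Replace each $T_\xi$ by $T_\xi\cap\Tr(\mu)$.
\end{proof}

For instance, if $\mu=\nu^+$ with $\nu$ regular, every $T_\xi$ can be
$\{\beta<\mu\mid\cf(\beta)=\nu\}$.

For the rest of this section, fix an infinite set $S$, a filter $F$ over $S$, a
sufficiently large regular cardinal $\theta$, and a well-ordering $\lhd$ of $H(\theta)$. A
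\emph{model} means a countable elementary submodel of $\seq{H(\theta),\in,\lhd,S,F}$. For
$\mu$ as in Lemma \ref{traces}, let $\seq{T^\mu_\xi\mid\xi<\mu}$ be the $\lhd$-least
sequence given by that lemma. For $\gamma<\om_1$, fix an injection
$e_\gamma:\gamma+1\to\om$.

For a model $M$ and $s\in S$, let $M(s)$ be the Skolem hull of $M\cup\{s\}$. Its elements
are the values $g(s)$ of the functions $g\in M$ with domain $S$. If $s\notin M$, let
\begin{align*}
\mu(M,s)&=\text{the least ordinal $\mu\in M$ with $M(s)\cap\mu\not\subseteq M$},\\
\gamma(M,s)&=\text{the least ordinal in $M(s)\setminus M$}.
\end{align*}
Since $M$ contains a bijection between $S$ and $\size{S}$, these ordinals exist and
$\gamma(M,s)<\mu(M,s)\le\size{S}$. The next lemma is the usual analysis of end-extensions
of countable models.

\begin{lemma}\label{crit}
Let $M$ be a model, $s\in S\setminus M$, $\mu=\mu(M,s)$, and $\gamma=\gamma(M,s)$.
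\begin{enumerate}
\item If $A\in M$ and $\size{A}<\mu$, then $M(s)\cap A\subseteq M$.
\item $\mu$ is a regular uncountable cardinal.
\item $M\cap\mu=M(s)\cap\gamma$, and $\gamma$ is a limit ordinal.
\item If $\mu>\om_1$ is not greatly Mahlo, then $\gamma\notin\Tr(T^\mu_t)$ for some
$t\in M\cap\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use a bijection in $M$ between $A$ and $\size{A}$, and the minimality of $\mu$.

(2) By (1), and since $\om\subseteq M$, $\mu$ is an uncountable cardinal. Suppose it is
singular, and take a cofinal map $\pi:\cf(\mu)\to\mu$ in $M$. The least $i$ with
$\gamma<\pi(i)$ lies in $M(s)$, hence in $M$ by (1). Then
$\gamma\in M(s)\cap\pi(i)\subseteq M$, a contradiction.

(3) If $\alpha\in M\cap\mu$, then $M(s)\cap(\alpha+1)\subseteq M$, so $\alpha<\gamma$. The
other inclusion follows from the minimality of $\gamma$. If $\gamma=\alpha+1$, then
$\alpha\in M$ and so $\gamma\in M$, which is false.

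(4) First, $\gamma$ belongs to every club $C\subseteq\mu$ with $C\in M$. Otherwise
$\eta=\sup(C\cap\gamma)$ is in $M(s)\cap\gamma\subseteq M$, and the next element of $C$
above $\eta$ is in $M\cap\mu\subseteq\gamma$, which is absurd. It follows that
$\gamma\notin\bigtriangleup_{\xi<\mu}\Tr(T^\mu_\xi)$. The least $t<\gamma$ with
$\gamma\notin\Tr(T^\mu_t)$ belongs to $M(s)\cap\gamma\subseteq M$.
\end{proof}

\begin{define}
Let $M,s,\mu,\gamma$ be as in Lemma \ref{crit}, with $\mu$ not greatly Mahlo. We fix a
triple $w(M,s)=\seq{\mu,g,t}\in M$ such that:
\begin{enumerate}
\item $g$ is a function on $S$ with $g(s)=\gamma$.
\item If $\mu=\om_1$, then $t=e_\gamma(M\cap\om_1)$.
\item If $\mu>\om_1$, then $t<\mu$ and $\gamma\notin\Tr(T^\mu_t)$.
\end{enumerate}
Triples of the form $w(M,s)$ are called \emph{witnesses}. A pair $(M,N)$ of models
\emph{excludes} a witness $\seq{\mu,g,t}$ if either $\mu=\om_1$ and
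$M\cap\om_1\neq N\cap\om_1$, or $\mu>\om_1$ and there is $\beta\in N\cap T^\mu_t$ with
\[
\sup(N\cap\beta)<\sup(M\cap\mu)<\beta.
\]
\end{define}

Whether $(M,N)$ excludes $\seq{\mu,g,t}$ depends only on $M\cap\mu$ and $N\cap\mu$.

\begin{lemma}\label{exclude}
If $(M,N)$ excludes a witness $w$, then there is no $s\in S\setminus(M\cup N)$ with
$w(M,s)=w(N,s)=w$.
\end{lemma}
\begin{proof}
Suppose $s$ is such a point, and let $w=\seq{\mu,g,t}$ and $\gamma=g(s)$. Then
$\gamma(M,s)=\gamma(N,s)=\gamma$. If $\mu=\om_1$, we have
$e_\gamma(M\cap\om_1)=t=e_\gamma(N\cap\om_1)$, although $e_\gamma$ is injective.

Suppose $\mu>\om_1$, and let $\beta$ be as in the definition. Since
$\gamma\notin\Tr(T^\mu_t)$, some closed unbounded $C\subseteq\gamma$ is disjoint from
$T^\mu_t$. (If $\cf(\gamma)=\om$, take a cofinal $\om$-sequence of successor ordinals.) The
$\lhd$-least such $C$ lies in both $M(s)$ and $N(s)$.

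We have $\beta\in N\cap\mu\subseteq\gamma$ and $\beta\notin C$, so
$\eta=\sup(C\cap\beta)<\beta$. Also $\eta\in N(s)\cap\gamma\subseteq N$. Hence
$\eta\le\sup(N\cap\beta)<\sup(M\cap\mu)$, and we can pick $\alpha\in M\cap\mu$ above
$\eta$. Now $\min(C\setminus\alpha)$ belongs to $M(s)\cap\gamma=M\cap\mu\subseteq\beta$.
It is an element of $C\cap\beta$ above $\eta$, a contradiction.
\end{proof}

\begin{lemma}\label{key}
Let $\chi$ be an infinite cardinal with $\chi^+<\theta$, let $K$ be a finite set of regular
uncountable cardinals $\le\chi$, and let $W$ be a finite set of witnesses whose first
coordinates are in $K$. Let $\calS_0$ and $\calS_1$ be sets of models which are stationary
in $[H(\theta)]^\om$. Then there are $M\in\calS_0$ and $N\in\calS_1$ such that:
\begin{enumerate}
\item $(M,N)$ excludes every $w\in W$.
\item $\sup(M\cap\mu)<\sup(N\cap\mu)$ for every $\mu\in K$.
\item There is $J\in N$ with $M\in J$ and $\size{J}\le\chi$.
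\end{enumerate}
\end{lemma}
\begin{proof}
For $\mu\in K\setminus\{\om_1\}$, let $T^\mu$ be the intersection of $\Tr(\mu)$ with all
$T^\mu_t$ such that $\seq{\mu,g,t}\in W$ for some $g$. This set is stationary. We may
assume that every model in $\calS_0\cup\calS_1$ contains each $\mu\in K$, hence $\mu^+$,
and each $T^\mu$.

Let $\mu$ be regular and uncountable. Write $x\in_\mu M$ if there is $J\in M$ with $x\in J$
and $\size{J}<\mu$. Call a set $\calS$ of models \emph{$\mu$-large} if for every
$x\in H(\theta)$ there is $M\in\calS$ with $x\in_\mu M$. Stationary sets are $\om_1$-large,
and $\mu$-large sets are $\mu'$-large for all regular $\mu'\ge\mu$. We need two more
properties.
\begin{itemize}
\item[(a)] If $\calS$ is $\mu$-large and $y\in H(\theta)$, then
$\{M\in\calS\mid y\in_\mu M\}$ is $\mu$-large.
\item[(b)] If $\calS$ is $\mu$-large, all its members contain $\mu$, and $\calS$ is divided
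into fewer than $\mu$ pieces, then some piece is $\mu$-large.
\end{itemize}
For (a), note that $\seq{x,y}\in_\mu M$ implies $x\in_\mu M$ and $y\in_\mu M$. For (b),
suppose that for each $i$, the set $x_i$ shows that the $i$-th piece is not $\mu$-large.
Let $x$ be the set of all $x_i$, and take $M\in\calS$ and $J\in M$ with $x\in J$ and
$\size{J}<\mu$. Then $\bigcup\{y\in J\mid\size{y}<\mu\}$ belongs to $M$, has size $<\mu$,
and contains every $x_i$. So $M$ is in no piece, a contradiction.

We treat the elements $\mu$ of $K$ in increasing order. At the step for $\mu$, the current
$\calS_0$ and $\calS_1$ are $\mu$-large. We shrink them to $\mu^+$-large sets such that
every pair in $\calS_0\times\calS_1$ satisfies the parts of (1) and (2) concerning $\mu$.
For $k<2$, let
\[
E_k=\bigl\{\varepsilon<\mu\bigm|\{M\in\calS_k\mid\sup(M\cap\mu)=\varepsilon\}
\text{ is $\mu^+$-large}\bigr\}.
\]
Each $E_k$ is unbounded in $\mu$. Indeed, let $\alpha<\mu$. If $\alpha\in_\mu M$ then
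$\alpha<\sup(M\cap\mu)$, so $\{M\in\calS_k\mid\alpha<\sup(M\cap\mu)\}$ is $\mu^+$-large by
(a). By (b) for $\mu^+$, there is $\varepsilon\in E_k$ above $\alpha$.

If $\mu=\om_1$, choose $\varepsilon_0\in E_0$ and $\varepsilon_1\in E_1$ with
$\varepsilon_0<\varepsilon_1$, and keep the models $M\in\calS_k$ with
$M\cap\om_1=\varepsilon_k$.

Suppose $\mu>\om_1$. Let $C$ be the club of limit points of $E_0$ below $\mu$. By (a), we
may assume that $C\in_\mu N$ for all $N\in\calS_1$. If $C\in J\in N$ and $\size{J}<\mu$,
then the intersection of all clubs of $\mu$ lying in $J$ is a club subset of $C$ which
belongs to $N$. So there is $\beta_N\in N\cap C\cap T^\mu$. Since $\cf(\beta_N)>\om$, we
have $\eta_N=\sup(N\cap\beta_N)<\beta_N$. By (b) for $\mu^+$, shrink $\calS_1$ to a
$\mu^+$-large set on which $\beta_N$ and $\eta_N$ have constant values $\beta$ and $\eta$.
As $\beta\in C$, there is $\varepsilon\in E_0$ with $\eta<\varepsilon<\beta$. Keep the
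models $M\in\calS_0$ with $\sup(M\cap\mu)=\varepsilon$. Now for all $M\in\calS_0$ and
$N\in\calS_1$,
\[
\sup(N\cap\beta)<\sup(M\cap\mu)<\beta<\sup(N\cap\mu),
\]
which completes the step.

At the end, both sets are $\chi^+$-large. Take any $M\in\calS_0$. Since $M\in H(\theta)$,
there is $N\in\calS_1$ with $M\in_{\chi^+}N$, and this is (3).
\end{proof}

From now on, we fix an enumeration $\seq{b^M_i\mid i<\om}$ of each model $M$.

\section{On the problem of Erd\H os and Hajnal}

\begin{proof}[Proof of Theorem \ref{thmA} (2)]
Let $S=\la$ and let $F$ be the filter of co-bounded subsets of $\la$, which is
$\la$-complete. By Fact \ref{pcf} (1), take a stationary $\Lambda\subseteq[\la]^\om$ of
size $\cf([\la]^\om,\subseteq)$. For $a\in\Lambda$, let $M_a$ be the Skolem hull of $a$.
Intersecting $\Lambda$ with a club, we may assume that $M_a\cap\la=a$.

For $s\in\la\setminus a$ we have $\mu(M_a,s)\le\la$, so $w(M_a,s)$ is defined. Let $h_a(s)$
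be the least $i$ with $b^{M_a}_i=w(M_a,s)$. For $s\in a$, let $h_a(s)=0$. By Lemmas
\ref{easy} and \ref{tag}, it suffices to verify $(*)$ for these functions.

Let $\ell:\Lambda\to\om$. The models $M$ with $M\cap\la\in\Lambda$ form a stationary set,
and each of them includes $M_{M\cap\la}$. By Fodor's lemma, there are a stationary set
$\calS$ of such models, $n<\om$, and $b_0,\dotsc,b_n$ such that for all $M\in\calS$,
letting $a=M\cap\la$,
\[
\ell(a)=n\quad\text{and}\quad b^{M_a}_i=b_i\ \text{ for } i\le n.
\]
Let $W$ be the set of witnesses among $b_0,\dotsc,b_n$. By Lemma \ref{key} with $\chi=\la$,
there are $M,N\in\calS$ such that $(M,N)$ excludes every $w\in W$. Let $a=M\cap\la$ and
$a'=N\cap\la$. Then $(M_a,M_{a'})$ also excludes every $w\in W$.

The set $A=\la\setminus(a\cup a')$ is in $F$. If $s\in A$ and $h_a(s)=h_{a'}(s)=i\le n$,
then $w(M_a,s)=w(M_{a'},s)=b_i\in W$. This is impossible by Lemma \ref{exclude}.
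\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} (1)]
We have $\cf([\aleph_n]^\om,\subseteq)=\aleph_n$ for $1\le n<\om$, so these cases follow
from (2). Let $\la=\aleph_{\om+1}$. If $\cf([\aleph_\om]^\om,\subseteq)\le\la$, then
$\cf([\la]^\om,\subseteq)=\la$ and (2) applies again.

Otherwise, take $\seq{a_\alpha\mid\alpha<\la}$ as in Fact \ref{pcf} (2). Such families were
used to construct graphs in Shelah \cite{Sh13}; here Lemma \ref{tag} gives a short
argument. Let $F$ be the co-bounded filter over $\la$, and enumerate each $a_\alpha$
injectively as $\seq{a_\alpha(i)\mid i<\om}$. For each $\gamma<\la$, choose numbers
$h_\alpha(\gamma)$ $(\alpha<\gamma)$ so that the sets
$\{a_\alpha(i)\mid i\ge h_\alpha(\gamma)\}$ $(\alpha<\gamma)$ are pairwise disjoint. Let
$h_\alpha(\gamma)=0$ for $\alpha\ge\gamma$.

Let $\ell:\la\to\om$. Since $\la>\aleph_\om$, there are $\alpha<\beta<\la$ and $n$ such
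that $\ell(\alpha)=\ell(\beta)=n$ and $a_\alpha(i)=a_\beta(i)$ for all $i\le n$. Then no
$\gamma>\beta$ satisfies $h_\alpha(\gamma)=h_\beta(\gamma)\le n$. So $(*)$ holds, and
Lemmas \ref{easy} and \ref{tag} give the required graph.
\end{proof}

\section{On $\sigma$-complete ultrafilters}

In this section we prove the converse of Lemma \ref{easy} (2), and deduce Theorem
\ref{thmB}.

\begin{thm}\label{filter}
Suppose no cardinal $\le\cont$ is greatly Mahlo, and let $F$ be a $\sigma$-complete filter
over a set $S$. Then $\Gamma(F)$ is countably chromatic if and only if $F$ extends to a
$\sigma$-complete ultrafilter.
\end{thm}

Assume that $F$ does not extend to a $\sigma$-complete ultrafilter. Then $S$ is infinite,
and we use the notation of Section \ref{models}. For a model $M$, let
\[
S_M=\bigcap(F\cap M)\in F.
\]
Note that $S_M\cap M=\emptyset$: by elementarity a point of $S_M\cap M$ would lie in every
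member of $F$, and $F$ would extend to a principal ultrafilter.

For $s\in S_M$ we define a finite sequence $\code(M,s)\in M$. There are three cases,
according to the size of $\mu=\mu(M,s)$.

\smallskip
\emph{Case I: $\mu\le\cont$.} Let $\code(M,s)$ be the triple $w(M,s)$.

\smallskip
\emph{Case II: $\cont<\mu\le2^\cont$.} Let $D$ be the least cardinal with $2^D\ge\mu$. Then
$D\in M$ and $\om<D\le\cont$. Since $M$ contains an injection from $\mu$ into ${}^D2$, some
element of ${}^D2$ lies in $M(s)\setminus M$. Choose $g:S\to{}^D2$ in $M$ with
$g(s)\notin M$, and let $\code(M,s)=\seq{D,g}$. By the minimality of $D$ and Lemma
\ref{crit} (1),
\begin{equation}\tag{$\dagger$}
g(s)\rest\xi\in M\quad\text{for every }\xi\in M\cap D.
\end{equation}

\emph{Case III: $\mu>2^\cont$.} Let $D=\p(S)$, and let $g:S\to{}^D2$ send each point to the
characteristic function of its principal ultrafilter. Let $\code(M,s)=\seq{D,g}$.

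\smallskip
The case can be read off from the code. In Cases II and III, we also let
\[
u(M,s)=g(s)\rest(M\cap D).
\]

\begin{lemma}\label{new}
If $\code(M,s)=\seq{D,g}$, then no $y\in M\cap{}^D2$ extends $u(M,s)$.
\end{lemma}
\begin{proof}
Let $y\in M\cap{}^D2$. In Case II we have $y\neq g(s)$. The least point at which they
differ is in $M(s)\cap D$, hence in $M$ because $D\le\cont<\mu(M,s)$.

In Case III, suppose $y$ extends $u(M,s)$, and let $U=\{A\subseteq S\mid y(A)=1\}\in M$.
For $A\in M\cap\p(S)$, we have $A\in U$ if and only if $s\in A$. Since $s\in S_M$ and every
countable set in $M$ is a subset of $M$, the model $M$ satisfies that $U$ is a
$\sigma$-complete ultrafilter extending $F$. By elementarity this is true, contrary to our
assumption.
\end{proof}

For a function $y$, we write $y\rest M$ for its restriction to $\mathrm{dom}(y)\cap M$.

\begin{lemma}\label{few}
Let $M,N$ be models and $s\in S_M\cap S_N$ with $\code(M,s)=\code(N,s)=\seq{D,g}$. Suppose
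that:
\begin{enumerate}
\item There is $J\in N$ with $M\in J$ and $\size{J}\le\cont$.
\item If $D$ is a cardinal of uncountable cofinality, then
$\sup(M\cap\cf(D))<\sup(N\cap\cf(D))$.
\end{enumerate}
Then $u(M,s)=y\rest M$ for some $\{0,1\}$-valued function $y\in N$.
\end{lemma}
\begin{proof}
We may assume that all members of $J$ are countable.

In Case III, let $B=D\cap\bigcup J$. Then $B\in N$, $M\cap D\subseteq B$, and
$2^{\size{B}}\le2^\cont<\mu(N,s)$. By Lemma \ref{crit} (1), $y=g(s)\rest B$ is in $N$.

Consider Case II with $\cf(D)>\om$. The $\lhd$-least increasing cofinal map from $\cf(D)$
to $D$ is in $M\cap N$. So by (2), there is $\xi\in N\cap D$ with $M\cap D\subseteq\xi$. By
$(\dagger)$ for $N$, the function $y=g(s)\rest\xi$ is in $N$.

Finally, consider Case II with $\cf(D)=\om$. Then $M\cap D$ is cofinal in $D$, so by
$(\dagger)$ for $M$, the function $g(s)$ is the union of a subset of $M$. Thus $g(s)$
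belongs to
\[
B=\Bigl\{\bigcup z\Bigm| z\subseteq x\text{ for some }x\in J\Bigr\}.
\]
We have $B\in N$ and $\size{B}\le\cont<\mu(N,s)$, so $g(s)\in N$ by Lemma \ref{crit} (1).
This contradicts the definition of $\code(N,s)$, and so this case does not occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filter}]
One direction is Lemma \ref{easy} (2). For the other, we keep the assumption above and
construct a family satisfying $(*)$. Lemma \ref{tag} then shows that $\Gamma(F)$ is not
countably chromatic.

For a model $M$, let $Q_M$ be the set of all functions from subsets of $M$ into $\{0,1\}$.
Let $\Lambda$ be the set of pairs $\seq{M,z}$ where $M$ is a model and $z:\om\to Q_M$. For
$\seq{M,z}\in\Lambda$ and $s\in S_M$, let
\[
h_{M,z}(s)=2^i3^k,
\]
where $i$ and $k$ are as follows. The number $i$ is least with $b^M_i=\code(M,s)$. If Case
II or III holds and $u(M,s)$ is in the range of $z$, then $k=j+1$ for the least $j$ with
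$z(j)=u(M,s)$. Otherwise $k=0$. For $s\notin S_M$, let $h_{M,z}(s)=0$.

Let $\ell:\Lambda\to\om$ be given.

\begin{claim}\label{root}
For every model $M$ there are $n_M<\om$ and $p_M:n_M\to Q_M$ with the following property.
For every countable $Z\subseteq Q_M$, there is $z:\om\to Q_M$ extending $p_M$ such that
$\ell(M,z)=n_M$ and $Z\subseteq\mathrm{ran}(z)$.
\end{claim}
\begin{proof}
Otherwise, for each $n<\om$ and $p:n\to Q_M$, fix a countable $Z_p\subseteq Q_M$ showing
that $n$ and $p$ fail. Take a non-empty countable $Z\subseteq Q_M$ with $Z_p\subseteq Z$
for all $p\in{}^{<\om}Z$, and a surjection $z:\om\to Z$. Let $n=\ell(M,z)$ and
$p=z\rest n$. Then $z$ contradicts the choice of $Z_p$.
\end{proof}

By Fodor's lemma, there are a stationary set $\calS$ of models, $n<\om$, and
$b_0,\dotsc,b_n$ such that $n_M=n$ and $b^M_i=b_i$ for all $M\in\calS$ and $i\le n$. If
$b_i$ is a code from Case II or III, write $b_i=\seq{D_i,g_i}$. For $M\in\calS$, let $I_M$
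be the set of pairs $\seq{i,j}$ with $i\le n$ and $j<n$ such that:
\begin{itemize}
\item $b_i$ is a code from Case II or III,
\item $p_M(j)$ has domain $M\cap D_i$, and
\item no member of $M\cap{}^{D_i}2$ extends $p_M(j)$.
\end{itemize}
Shrinking $\calS$, we may assume that $I_M$ has a constant value $I$.

The next claim takes a limit of partial functions along an ultrafilter, as in the argument
on trees of Baumgartner--Malitz--Reinhardt \cite{BMR}.

\begin{claim}\label{split}
There are stationary $\calS_0,\calS_1\subseteq\calS$ such that for all $M\in\calS_0$,
$N\in\calS_1$, and $\seq{i,j}\in I$, the functions $p_M(j)$ and $p_N(j)$ differ at some
point of their common domain.
\end{claim}
\begin{proof}
Take an ultrafilter $\mathcal U$ over $\calS$ containing $\calS\cap C$ for every club
$C\subseteq[H(\theta)]^\om$. All members of $\mathcal U$ are stationary. For
$\seq{i,j}\in I$, define $y_{ij}:D_i\to2$ by requiring
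\[
\{N\in\calS\mid d\in N\text{ and }p_N(j)(d)=y_{ij}(d)\}\in\mathcal U
\quad\text{for each }d\in D_i.
\]
Stationarily many $M\in\calS$ contain all the $y_{ij}$. For such an $M$ and
$\seq{i,j}\in I$, there is $d_{ij}\in M\cap D_i$ with $p_M(j)(d_{ij})\neq y_{ij}(d_{ij})$.
By Fodor's lemma, the points $d_{ij}$ can be taken independent of $M$ on a stationary set
$\calS_0$. Let $\calS_1$ consist of the $N\in\calS$ such that $d_{ij}\in N$ and
$p_N(j)(d_{ij})=y_{ij}(d_{ij})$ for all $\seq{i,j}\in I$. Since $I$ is finite,
$\calS_1\in\mathcal U$.
\end{proof}

Let $W$ be the set of codes from Case I among $b_0,\dotsc,b_n$. Let $K$ consist of the
first coordinates of the members of $W$, together with the uncountable cardinals of the
form $\cf(D_i)$ where $b_i$ is a code from Case II. Apply Lemma \ref{key} with
$\chi=\cont$, and obtain $M\in\calS_0$ and $N\in\calS_1$.

By Claim \ref{root}, choose $z\supseteq p_M$ and $z'\supseteq p_N$ such that
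$\ell(M,z)=\ell(N,z')=n$, and the range of $z$ contains $y\rest M$ for every
$\{0,1\}$-valued function $y\in N$. We check that $\seq{M,z}$, $\seq{N,z'}$, and
$A=S_M\cap S_N$ are as required in $(*)$.

Suppose $s\in A$ and $h_{M,z}(s)=h_{N,z'}(s)=2^i3^k\le n$. Then $i,k\le n$ and
\[
\code(M,s)=\code(N,s)=b_i.
\]
By Lemma \ref{exclude}, $b_i\notin W$. So $b_i=\seq{D_i,g_i}$ comes from Case II or III. By
Lemma \ref{few}, $u(M,s)$ is in the range of $z$. Hence $k=j+1$ for some $j<n$, and
\[
u(M,s)=z(j)=p_M(j),\qquad u(N,s)=z'(j)=p_N(j).
\]
Lemma \ref{new} gives $\seq{i,j}\in I_M=I$. But $p_M(j)$ and $p_N(j)$ are both restrictions
of the function $g_i(s)$, which contradicts Claim \ref{split}.
\end{proof}

For a regular uncountable $\la$, let $\Gamma_\la$ be $\Gamma(F)$ for the co-bounded filter
$F$ over $\la$. Two functions from $\la$ to $\om$ are adjacent in $\Gamma_\la$ when they
are eventually different.

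\begin{cor}\label{uniform}
Suppose no cardinal $\le\cont$ is greatly Mahlo, and let $\la$ be regular and uncountable.
Then $\Gamma_\la$ is countably chromatic if and only if $\la$ carries a $\sigma$-complete
uniform ultrafilter.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) $\Rightarrow$ (2). Let $\Gamma$ be a graph on a cardinal $\la\ge\ka$, and for each
$x\in\p_\ka\la$ let $c_x:x\to\om$ be a proper coloring of the subgraph induced on $x$. Take
a $\sigma$-complete fine ultrafilter $U$ over $\p_\ka\la$. Give $\alpha<\la$ the color $n$
for which $\{x\mid\alpha\in x,\ c_x(\alpha)=n\}\in U$. This is a proper coloring of
$\Gamma$.

(2) $\Rightarrow$ (1). Let $\la\ge\ka$ be regular. By Lemma \ref{easy} (1) and $\BE(\ka)$,
the graph $\Gamma_\la$ is countably chromatic. By Corollary \ref{uniform}, $\la$ carries a
$\sigma$-complete uniform ultrafilter. So $\ka$ is $\om_1$-strongly compact by Fact
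\ref{sc}.
\end{proof}

\section{On the size of the continuum}

In this section we prove Theorem \ref{thmC}. Assume GCH, and suppose the least
$\om_1$-strongly compact cardinal $\ka$ is singular. By Fact \ref{sc} and the minimality of
$\ka$, unboundedly many regular cardinals below $\ka$ carry no $\sigma$-complete uniform
ultrafilter. Fix such a cardinal $\nu$ with $\cf(\ka)<\nu<\ka$.

Kunen and Prikry \cite{KP} showed that, for regular $\rho$, every uniform ultrafilter over
$\rho^+$ projects to a uniform ultrafilter over $\rho$. So $\nu^+$ and $\nu^{++}$ carry no
$\sigma$-complete uniform ultrafilter either. The next lemma is a standard argument on
indecomposable ultrafilters (cf.\ Silver \cite{Si}).

\begin{lemma}\label{small}
If $U$ is a $\sigma$-complete ultrafilter over a set $A$, then $\size{{}^A\nu/U}\le\nu$.
\end{lemma}
\begin{proof}
Let $f_\xi:A\to\nu$ for $\xi<\nu^+$, and put $f(x)=\seq{f_\xi(x)\mid\xi<\nu^+}$. The range
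of $f$ has size at most $\nu^{++}$. Choose $B\in U$ with $\size{f[B]}$ minimal. Then $f$
projects $U$ to a $\sigma$-complete uniform ultrafilter over $f[B]$, so $\size{f[B]}<\nu$.
Each $f_\xi\rest B$ factors through $f$, and there are only $\nu$ functions from $f[B]$ to
$\nu$. Hence two of the $f_\xi$'s agree on $B$.
\end{proof}

Let $\Fn(X,2)$ denote the poset of finite partial functions from $X$ to $2$. Let
$\mathbb P=\Fn(\nu,2)$, and let $G$ be $(V,\mathbb P)$-generic. In $V[G]$ we have
$2^\om=\nu$. The following two lemmas give Theorem \ref{thmC}.

\begin{lemma}
$\BE(\ka)$ holds in $V[G]$.
\end{lemma}
\begin{proof}
Let $\dot\Gamma$ be a name for a graph on a cardinal $\la\ge\ka$ whose subgraphs of size
$<\ka$ are forced to be countably chromatic. In $V$, for each $x\in\p_\ka\la$ choose a name
$\dot c_x$ for a proper coloring of $\dot\Gamma\rest x$ with values in $\om$. Take a
$\sigma$-complete fine ultrafilter $U$ over $\p_\ka\la$, with ultrapower embedding
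$j:V\to M$. In $M$, $\dot c=[x\mapsto\dot c_x]_U$ is a $j(\mathbb P)$-name for a proper
coloring, with values in $\om$, of the restriction of $j(\dot\Gamma)$ to a set including
$j[\la]$.

Let $\mathbb Q=\Fn(j(\nu)\setminus j[\nu],2)$. Every condition of
$j(\mathbb P)=\Fn(j(\nu),2)$ has the form $j(p)\cup q$ with $p\in\mathbb P$ and
$q\in\mathbb Q$. By density, for each $\alpha<\la$ there are $p_\alpha\in G$,
$q_\alpha\in\mathbb Q$, and $n_\alpha<\om$ such that in $M$,
\[
j(p_\alpha)\cup q_\alpha\Vdash\dot c(j(\alpha))=n_\alpha.
\]
By Lemma \ref{small}, $\size{j(\nu)}\le2^\om$ in $V[G]$. A product of at most $2^\om$
two-point spaces is separable, so in $V[G]$ we can write
$\mathbb Q=\bigcup_{m<\om}\mathbb Q_m$ with each $\mathbb Q_m$ centered. Choose $m_\alpha$
with $q_\alpha\in\mathbb Q_{m_\alpha}$, and color $\alpha$ by $\seq{n_\alpha,m_\alpha}$.

Suppose $\alpha$ and $\beta$ are adjacent and have the same color. Take $p\in G$ which
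extends $p_\alpha$ and $p_\beta$ and forces that they are adjacent. Then
$j(p)\cup q_\alpha\cup q_\beta$ is a condition. In $M$ it forces that $j(\alpha)$ and
$j(\beta)$ are adjacent and have the same value under $\dot c$, a contradiction.
\end{proof}

\begin{lemma}
$\ka$ is not $\om_1$-strongly compact in $V[G]$.
\end{lemma}
\begin{proof}
Suppose it is. In $V[G]$ we have $\cf(\ka)<2^\om$, so by Fact \ref{sc} some $\ka'<\ka$ is
$\om_1$-strongly compact there. Take a regular $\rho>\ka'$ which carries no
$\sigma$-complete uniform ultrafilter in $V$. Some $p\in G$ forces that a name $\dot U$ is
such an ultrafilter over $\rho$. As no measurable cardinal is $\le2^\om$, $p$ also forces
that $\dot U$ is $\nu^+$-complete.

In $V$, the ideal $\{A\subseteq\rho\mid p\Vdash A\notin\dot U\}$ is proper,
$\nu^+$-complete, and contains all bounded sets. It is $\om_1$-saturated because
$\mathbb P$ has the countable chain condition. Since $2^\om\le\nu$, this ideal has an atom
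by the Ulam--Tarski theorem (see \cite[Chapter 10]{J}). The atom yields a $\sigma$-complete
uniform ultrafilter over $\rho$ in $V$, a contradiction.
\end{proof}

When there is a greatly Mahlo cardinal $\le2^\om$, our results do not determine the least
$\ka$ with $\BE(\ka)$.

\begin{question}
Does $\BE(\ka)$ imply, in ZFC, that every $\ka$-complete filter extends to a
$\sigma$-complete filter whose dual ideal is $\om_1$-saturated? Can $\BE(\beth_\om)$ hold
if the continuum is large enough?
\end{question}

\end{document}
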